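\documentclass{amsart}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\numberwithin{equation}{section}

\usepackage{amscd}
\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\Ql}{{\bf Q}_\ell}
\newcommand{\Fp}{{\bf F}_p}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cO}{{\mathcal O}}

\begin{document}

\title[The Griffiths group in positive characteristic]{On the Griffiths
group of a Calabi-Yau complete intersection in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that in every characteristic $p>0$ the Griffiths group of the
generic quintic threefold has infinite rank, and likewise for the other
Calabi-Yau threefolds that are complete intersections in projective
space.  Over the complex numbers these are theorems of Clemens and
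Paranjape.  For every $p$ we also give an explicit smooth quintic over
the algebraic closure of $\Fp(\lambda)$ whose Griffiths group has
infinite rank.  When $p\neq 5$ it is the Dwork quintic.
\end{abstract}
\maketitle

\section{Introduction}

Let $X\subseteq{\bf P}^n$ be a smooth threefold over an algebraically
closed field $\Omega$, cut out by $r=n-3$ forms of degrees $2\leq
d_1\leq\dots\leq d_r$.  Its canonical bundle is trivial when
$d_1+\cdots+d_r=n+1$, that is, when the multidegree is one of
\begin{equation}\label{types}
(5),\quad (2,4),\quad (3,3),\quad (2,2,3),\quad (2,2,2,2).
\end{equation}
The Griffiths group ${\rm Griff}(X)$ is the group of homologically
trivial $1$-cycles on $X$ modulo algebraic equivalence.  Since
$b_4(X)=1$, a $1$-cycle is homologically trivial exactly when its degree
is zero.

For a very general complex quintic, Griffiths \cite{GR} showed that ${\rm
Griff}(X)$ is not a torsion group, and Clemens \cite{CL} showed that it
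has infinite rank.  Paranjape \cite{PA} extended the latter theorem to
other complete intersections with trivial canonical bundle, and Voisin
\cite{VO} to the very general deformation of any nonrigid complex
Calabi-Yau threefold.  Less is known in characteristic $p$.  Katz
\cite[Exp.~XX]{SGA} gave an $\ell$-adic version of Griffiths's theorem,
Fakhruddin \cite{FA} studied cycles on generic abelian varieties, and
Schoen \cite{SC2} and Gordon-Joshi \cite{GJ} obtained results on torsion.
As far as we know, the analogue of Clemens's theorem has been open for
every $p$.  The proofs over ${\bf C}$ rely on Hodge theory, and
spreading out their conclusion gives at best any fixed finite rank for
$p$ outside a finite set that depends on that rank.

Our first result establishes this analogue, with no restriction on $p$.

\begin{theorem}\label{main1}
Suppose that $\Omega$ has characteristic $p>0$, that the multidegree of
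$X$ is one of those in \eqref{types}, and that the coefficients of the
equations of $X$ are algebraically independent over $\Fp$.  Then ${\rm
Griff}(X)\otimes{\bf Q}$ is infinite-dimensional.
\end{theorem}

In particular, the conclusion holds for very general $X$ when $\Omega$ is
uncountable.  Our second result shows that for the quintic one
transcendental parameter is enough.

\begin{theorem}\label{main2}
Suppose that $\Omega$ has characteristic $p>0$ and that
$\lambda\in\Omega$ is transcendental over $\Fp$.  Let $X\subseteq{\bf
P}^4$ be defined by
\begin{align*}
x_0^5+x_1^5+x_2^5+x_3^5+x_4^5&=\lambda x_0x_1x_2x_3x_4 &&\text{if
$p\neq5$,}\\
x_0^4x_1+x_1^4x_2+x_2^4x_3+x_3^4x_4+x_4^4x_0&=\lambda x_0x_1x_2x_3x_4
&&\text{if $p=5$.}
\end{align*}
Then $X$ is smooth and ${\rm Griff}(X)\otimes{\bf Q}$ is
infinite-dimensional.
\end{theorem}

{\it Remark}.  Over the algebraic closure of a finite field, rational and
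numerical equivalence are conjectured to agree up to torsion.  So no
example is expected over an algebraically closed field smaller than that
of Theorem~\ref{main2}.

In both theorems the cycles come from curves in the fibers of a pencil of
K3 surfaces, which lies on a degeneration of $X$ in the first case and on
a quotient of $X$ in the second.  The degeneration and the use of rigid
rational curves go back to Clemens \cite{CL} (see also S.~Katz
\cite{SK}).  Cycles in fibers where the Picard number jumps were used by
Schoen \cite{SC1} for modular threefolds in characteristic zero.  The main
point here is the proof of independence.  A relation among the curves
gives a cohomology class on the base of the pencil whose residues are the
classes of the curves.  By a weight argument, which is an $\ell$-adic
counterpart of Beilinson's rigidity of regulators \cite{BE}, this class
comes from the parameter space of the K3 surfaces.  If the pencil meets a
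Noether-Lefschetz divisor twice, the residue therefore cannot vanish at
only one of the two points.  To pass to algebraic equivalence in
Theorem~\ref{main1}, we use the slopes of Frobenius where the complex
proofs use Hodge numbers.

Section 2 sets up the $\ell$-adic invariant of a cycle, and section 3
contains the independence theorem (Theorem~\ref{indep}).  In section 4 we
construct infinitely many Noether-Lefschetz divisors that carry smooth
rational curves.  Theorem~\ref{main1} is proved in section 5 and
Theorem~\ref{main2} in section 6.  Section 7 is an appendix, giving a
bound for Picard numbers in characteristic $p$ that is needed in
section~4.

\section{Cycles and $\ell$-adic homology}

Fix a prime $\ell\neq p$ and let $k$ be the algebraic closure of $\Fp$.
For a field $K$ we write $G_K={\rm Aut}(\bar{K}/K)$.  In this section $K$
is finitely generated over $\Fp$, and a variety is a separated scheme of
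finite type over $\bar{K}$.

For a variety $Y$, let $B(Y)$ be the group of $1$-cycles modulo algebraic
equivalence, tensored with ${\bf Q}$.  It is covariant for proper maps,
and for $Y'\subseteq Y$ closed there is an exact sequence
(\cite[section 10.3]{FU})
\begin{equation}\label{locB}
B(Y')\to B(Y)\to B(Y\setminus Y')\to 0.
\end{equation}
If $\dim Y'\leq2$, then $B(Y')$ is finite-dimensional, by resolution of
singularities of surfaces and the theorem of the base.  The space $B(Y)$
does not change under extension of the algebraically closed ground field,
as one sees by spreading out and specializing.  For $X$ as in section 1,
${\rm Griff}(X)\otimes{\bf Q}$ has codimension one in $B(X)$.  Our task is
thus to prove that $B(X)$ is infinite-dimensional, and we may do so over
any convenient algebraically closed field of definition.

Any finite collection of varieties and morphisms is defined over a finite
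extension of $K$, so their cohomology groups are representations of an
open subgroup of $G_K$.  We call such representations {\it Galois
modules}, and we allow the open subgroup to be shrunk at will.  A vector is
{\it finite\/} if it is fixed by an open subgroup.  Put
\[ H_i(Y)=H^i_c(Y,\Ql(1))^\vee. \]
By \cite[3.3.4]{DE1}, the weights of $H_i(Y)$ are $\geq 2-i$.  If $Y$ is a
smooth threefold, then $H_3(Y)=H^3(Y,\Ql(2))$.  For $Y'\subseteq Y$
closed we have the exact sequence
\begin{equation}\label{locH}
\cdots\to H_i(Y')\to H_i(Y)\to H_i(Y\setminus Y')
\xrightarrow{\partial}H_{i-1}(Y')\to\cdots.
\end{equation}

Let $Z(Y)$ be the $\Ql$-vector space with basis the integral closed curves
in $Y$.  If $C\subseteq Y$ is closed of dimension $\leq1$, then $H_3(C)=0$
and $H_2(C)$ is the subspace of $Z(Y)$ spanned by the curves in $C$.
Define $N(Y)\subseteq Z(Y)$ to be the set of all $\partial\gamma$, where
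$C$ is such a subset and $\gamma\in H_3(Y\setminus C)$ is finite.  For
$C\subseteq C'$ the sequence
\[ 0\to H_3(Y\setminus C)\to H_3(Y\setminus C')\to H_2(C'\setminus C) \]
is exact, so membership of a cycle in $N(Y)$ can be tested with any $C$
containing its support.  In particular, $N(Y)$ is a subspace.  (For a
smooth projective threefold, it consists of the homologically trivial
cycles whose $\ell$-adic Abel-Jacobi invariant is zero.)

\begin{lemma}\label{open}
Let $Y^\circ\subseteq Y$ be open.  Restriction of cycles maps $N(Y)$ into
$N(Y^\circ)$, and maps it onto $N(Y^\circ)$ if $\dim(Y\setminus
Y^\circ)\leq1$.
\end{lemma}

{\it Proof}.  For the first assertion, restrict $\gamma$ to
$Y^\circ\setminus C$.  For the second, note that if $C\subseteq Y^\circ$ is
closed of dimension $\leq 1$, then $Y^\circ\setminus C$ is the complement
in $Y$ of a closed subset of dimension $\leq1$.

\begin{lemma}\label{special}
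Extend the $\epsilon$-adic valuation of $K(\epsilon)$ to an algebraic
closure, with residue field $\bar{K}$, and let $R$ be its valuation ring
in a finite extension of $K(\epsilon)$.  Let ${\mathcal X}$ be a proper
$R$-scheme with geometric generic fiber $X$ and geometric special fiber
$X_0$.  Let ${\mathcal C}_1,\dots,{\mathcal C}_s\subseteq{\mathcal X}$ be
smooth proper curves over $R$ with connected geometric fibers
$\tilde{C}_i\subseteq X$ and $C_i\subseteq X_0$.  If $\sum
a_i\tilde{C}_i\in N(X)$, then $\sum a_iC_i\in N(X_0)$.
\end{lemma}

{\it Proof}.  Dualize the specialization maps in the cohomology of the
proper pair $({\mathcal X},\bigcup{\mathcal C}_i)$.  We get a map
$H_3(X\setminus\bigcup\tilde{C}_i)\to H_3(X_0\setminus\bigcup C_i)$ that is
compatible, through $\partial$, with $\tilde{C}_i\mapsto C_i$.  It is
equivariant for the decomposition group.  Open subgroups of that group
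have open image in $G_K$, so finite vectors go to finite vectors.

\smallskip
We say that a Galois module $V$ {\it has no curve part\/} if there is no
smooth projective curve $\Gamma$ over $\bar{K}$ such that $V$ and
$H^1(\Gamma,\Ql)^\vee$ have a common irreducible constituent as
representations of some open subgroup.  This property passes to
subquotients and to extensions.  It holds if $-1$ is not a weight of $V$.

\begin{proposition}\label{alg}
If $H_3(Y)$ has no curve part, then every $1$-cycle on $Y$ that is
algebraically equivalent to zero lies in $N(Y)$.
\end{proposition}

{\it Proof}.  Such cycles are generated by the differences
$[\Sigma_a]-[\Sigma_b]$, where $\Gamma$ is a smooth connected projective
curve, $a,b\in\Gamma$ are distinct, and $\Sigma\subseteq Y\times\Gamma$ is
an integral surface dominating $\Gamma$.  Let
$C=\Sigma_a\cup\Sigma_b\subseteq Y$.  The projection
$\pi:\Sigma\to\Gamma$ is flat of relative dimension one, so there is a
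trace map $R\pi_!\Ql(1)[2]\to\Ql$.  Its transpose, followed by the direct
image under the proper map $\Sigma\to Y$, gives a commutative diagram of
Galois modules with exact rows
\[ \begin{CD}
H^1(\Gamma,\Ql)^\vee @>>> H^1_c(\Gamma\setminus\{a,b\},\Ql)^\vee @>>>
\Ql a\oplus\Ql b\\
@VVV @VVV @VVV\\
H_3(Y) @>>> H_3(Y\setminus C) @>{\partial}>> H_2(C).
\end{CD} \]
The right vertical arrow sends $a-b$ to $[\Sigma_a]-[\Sigma_b]$, and the
left one is zero by hypothesis.  Since $\Gamma$ is connected, $a-b$ lifts
to the middle term of the top row.  The image of the lift in
$H_3(Y\setminus C)$ does not depend on its choice, so this image is
finite.

\section{Curves in the fibers of a pencil}

Let $\cM$ be a smooth geometrically connected variety over $\Fp$ with
function field $M$, and let $\pi:\cS\to\cM$ be a smooth projective family
of K3 surfaces.  Put $H=R^2\pi_*\Ql(1)$.  We use the same letter for a
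lisse sheaf and for the corresponding representation of $G_M$.  Let
$H_f\subseteq H$ be the subspace of vectors whose orbit under $G_{Mk}$ is
finite.  It is stable under $G_M$, and we put
\[ W=H/H_f. \]
This is a lisse sheaf, pure of weight $0$.  The group $G_{Mk}$ acts
semisimply on $H$ (\cite[3.4.1]{DE1}), so no nonzero vector of $W$ has a
finite orbit under $G_{Mk}$.

\begin{lemma}\label{rigid}
Let $F$ be a finitely generated extension of $M$, and let $G_F$ act by
conjugation on its normal subgroup $G_{F\bar{M}}$.  Every continuous
$G_F$-equivariant homomorphism $\phi:G_{F\bar{M}}\to W(1)$ is zero.
\end{lemma}

{\it Proof}.  As $W(1)$ is torsion-free, we may replace $F$ by a finite
extension.  By de Jong \cite{DJ}, we may thus assume that $F$ is the
function field of a smooth, projective, geometrically connected variety
$V$ over a finite extension $M_1$ of $M$.  Let $I$ be an inertia group at a
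prime divisor of $V_{\bar{M}}$.  The restriction of $\phi$ to $I$ factors
through the maximal pro-$\ell$ quotient ${\bf Z}_\ell(1)$, so it is given
by a vector $w\in W$.  This vector is fixed by the decomposition group of
the divisor in $G_F$, whose image in $G_M$ is open.  Hence $w=0$.

By purity of the branch locus, $\phi$ factors through
$\pi_1(V_{\bar{M}})$.  It is therefore given by a $G_{M_1}$-equivariant
map $H^1(V_{\bar{M}},\Ql)^\vee\to W(1)$.  The source is pure of weight $-1$
and the target is pure of weight $-2$, so $\phi=0$.

\smallskip
Now let $K$ be finitely generated over $\Fp$ and suppose given an
embedding $M\subseteq K(u)$, where $u$ is an indeterminate.  We make the
following hypothesis:
\begin{equation}\label{hyp}
\text{$Mk$ is separably closed in $\bar{K}(u)$.}
\end{equation}
Equivalently, $G_{\bar{K}(u)}\to G_{Mk}$ is surjective.  Let
$U\subseteq{\bf A}^1_{\bar{K}}$ be a nonempty open set on which the
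embedding defines a morphism $z:U\to\cM_k$.  Let $Y\to U$ be the pullback
of $\cS$.  It is a smooth threefold over $\bar{K}$.

\begin{proposition}\label{descent}
Assume \eqref{hyp}.  Let $U'\subseteq U$ be open and nonempty, and let
$\xi\in H^1(U',z^*W(1))$ be finite.  Then the image of $\xi$ in
$H^1(G_{\bar{K}(u)},W(1))$ is the pullback of a class $\eta\in
H^1(G_{Mk},W(1))$.
\end{proposition}

{\it Proof}.  Choose a finite extension $L$ of $K$ such that $U'$ comes
from an open set $U'_L\subseteq{\bf A}^1_L$ and $\xi$ is fixed by $G_L$.
By \eqref{hyp} we have $H^0(U',z^*W(1))=0$.  The Hochschild-Serre spectral
sequence in continuous cohomology (\cite{JA}) then shows that $\xi$ comes
from $H^1(U'_L,z^*W(1))$.  Put $F=L(u)$ and let $\xi_F\in H^1(G_F,W(1))$ be
the restriction of this class to the generic point.

The kernel $G_{F\bar{M}}$ of $G_F\to G_M$ acts trivially on $W(1)$.  The
restriction of $\xi_F$ to this kernel is thus an equivariant homomorphism,
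and it vanishes by Lemma~\ref{rigid}.  So $\xi_F$ is inflated from the image
of $G_F$ in $G_M$.  That image contains $G_{Mk}$ by \eqref{hyp}, and we
obtain $\eta$ by restriction to $G_{Mk}$.

\begin{theorem}\label{indep}
Assume \eqref{hyp}.  Let $D_1,\dots,D_s$ be distinct prime divisors of
$\cM_k$.  For each $i$, suppose given \\
{\bf (a)} two distinct points $u_i,u_i'\in U(\bar{K})$ that $z$ maps to the
generic point of $D_i$, and \\
{\bf (b)} an integral curve $C_i$ in the fiber $Y_{u_i}$ whose class has
nonzero image in the stalk of $W$. \\
Then no nontrivial linear combination of $C_1,\dots,C_s$ lies in $N(Y)$.
\end{theorem}

{\it Proof}.  Suppose that $\sum a_iC_i=\partial\gamma$, where $\gamma\in
H^3(Y\setminus\bigcup C_i,\Ql(2))$ is finite.  Put
$U'=U\setminus\{u_1,\dots,u_s\}$ and let $Y'$ be the part of $Y$ over
$U'$.  A K3 surface has no cohomology in odd degrees, so the Leray spectral
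sequence gives
\[ H^3(Y',\Ql(2))=H^1(U',z^*H(1)). \]
Under this identification the boundary map to $H^2(Y_{u_i},\Ql(1))$ is, up
to sign, the residue at $u_i$.  This boundary map sends $\gamma|_{Y'}$ to
$a_i[C_i]$.  Projecting to $W$, we obtain a finite class $\xi\in
H^1(U',z^*W(1))$ whose residue at $u_i$ is the image of $\pm a_i[C_i]$.
Its residue at $u_i'$ is zero, because $u_i'\in U'$.

Let $\eta$ be as in Proposition~\ref{descent}.  Since $W$ is lisse along
$D_i$, the restriction of $\eta$ to an inertia group at $D_i$ is a
homomorphism ${\bf Z}_\ell(1)\to W(1)$.  Whether it vanishes does not
depend on the choice of inertia group.  The residues of $\xi$ are
described in the same way.  By (a), the valuation of $\bar{K}(u)$ at either
$u_i$ or $u_i'$ restricts on $Mk$ to a positive multiple of the valuation of
$D_i$.  The induced map of inertia groups is multiplication by that
positive integer on ${\bf Z}_\ell(1)$.  Using $u_i'$, we see that $\eta$
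vanishes on inertia at $D_i$.  Using $u_i$, we then see that $\xi$ has
residue zero at $u_i$.  By (b), this forces $a_i=0$.

\smallskip
We shall verify \eqref{hyp} with the help of the following observation.

\begin{lemma}\label{galois}
Suppose that $K(u)$ is purely transcendental over $M$.  Then the separable
closure $M'$ of $Mk$ in $\bar{K}(u)$ lies in $K^{\rm sep}(u)$ and is Galois
over $Mk$.
\end{lemma}

{\it Proof}.  The first assertion holds because $\bar{K}(u)$ is purely
inseparable over $K^{\rm sep}(u)$.  The minimal polynomial over $Mk$ of an
element of $M'$ remains irreducible over the purely transcendental
extension $Kk(u)$.  It has a root in the Galois extension $K^{\rm sep}(u)$
of $Kk(u)$, so it splits there.

\section{Generic complete intersections and rational curves}

We use two known facts about the family of all smooth complete
intersections of a given multidegree in characteristic $p$.  We need them
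only when the dimension $m$ is $2$ or $3$ and the canonical bundle is
trivial.

First, the geometric monodromy representation on the primitive part of
$H^m$ is absolutely irreducible.  This follows from the theory of
Lefschetz pencils, applied to the equation of largest degree
(\cite[Exp.~XVII, XVIII]{SGA}, \cite[sections 4.2--4.4]{DE1}).  Second, the
members of a dense open subfamily are ordinary (Illusie \cite{IL}), so
that their Newton and Hodge polygons coincide.  Since $h^{m,0}=1$, at the
closed points of this subfamily both $0$ and $m$ occur as slopes of
Frobenius on the primitive part of $H^m$.

\begin{lemma}\label{nocurve}
Let $K_0$ be the field generated by the coefficients of the equations in
Theorem~$\ref{main1}$, let $K$ be a finitely generated purely
transcendental extension of $K_0$, and regard $X$ as a variety over
$\bar{K}$.  Then $H_3(X)$ has no curve part.
\end{lemma}

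{\it Proof}.  The representation of $G_K$ on $H_3(X)=H^3(X,\Ql(2))$ is
irreducible.  Suppose that it shares a constituent with
$H^1(\Gamma,\Ql)^\vee$ on an open subgroup, which we may take to be normal.
All of its constituents on that subgroup are conjugate, so each occurs in
$H^1(\Gamma',\Ql)^\vee$ for some conjugate $\Gamma'$ of $\Gamma$.  Spread
out $X$ and these curves over a variety dominating the space of equations.
At its closed points the slopes of $H^1(\Gamma',\Ql)^\vee$ lie in $[-1,0]$,
so the slopes of $H^3(X,\Ql)$ lie in $[1,2]$.  This contradicts generic
ordinarity.

\smallskip
Fix a multidegree from \eqref{types} and put
\[ (e_1,\dots,e_r)=(d_1-1,d_2,\dots,d_r). \]
Let $E$ be the affine space over $\Fp$ of tuples $(h_1,\dots,h_r)$ of forms
in $x_1,\dots,x_n$ of degrees $e_1,\dots,e_r$.  Let $P$ be the
corresponding product of $r$ projective spaces.  In this section and the
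next, $\cM\subseteq P$ is the open set where the $h_i$ define a smooth
surface in ${\bf P}^{n-1}$, and $\cS\to\cM$ is the resulting family of K3
surfaces.  We write $h$ for the hyperplane class.

\begin{lemma}\label{Hf}
For this family, $H_f=\Ql h$.  Consequently the geometric generic fiber has
Picard number one, and the class of a smooth rational curve in any
geometric fiber has nonzero image in $W$.
\end{lemma}

{\it Proof}.  Otherwise $H_f$ meets the primitive cohomology nontrivially,
and hence contains it.  The geometric monodromy group is then finite.  A
power of each Frobenius element centralizes this group, so by Schur's lemma
it acts on the primitive cohomology as a scalar.  This is impossible when
the slopes $0$ and $2$ both occur.  The remaining assertions follow because
divisor classes on the generic fiber lie in $H_f$, and because a curve with
self-intersection $-2$ is not proportional to $h$.

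\begin{lemma}\label{lines}
Some fiber of $\cS$ over $\cM(k)$ contains two disjoint lines.
\end{lemma}

{\it Proof}.  After eliminating a linear equation if there is one, we have
$c=N-2$ equations in ${\bf P}^N$, of multidegree $(4)$, $(2,3)$, or
$(2,2,2)$.  Use coordinates $y_0,\dots,y_N$.  Let $L_1$ be the line with
coordinates $y_0,y_1$, let $L_2$ be the line with coordinates $y_2,y_3$,
and let $\Pi\cong{\bf P}^3$ be their span.  Among the tuples of forms
vanishing on $L_1\cup L_2$, we bound the codimension of those that vanish
at a given point $y$ and have Jacobian matrix of rank $<c$ there.  Below,
$e\geq2$ denotes the degree of one of the forms.

If $y\in L_1\cup L_2$, we may assume $y=(1,0,\dots,0)$.  The forms
$y_0^{e-1}y_j$ with $j\geq2$ show that a $c\times(N-1)$ submatrix of the
Jacobian matrix is arbitrary.  The codimension is at least $2>\dim(L_1\cup
L_2)$.

If $y\notin\Pi$, or if $N=3$ and $y\notin L_1\cup L_2$, there is a form of
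degree $e-1$ that vanishes on the lines but not at $y$.  The $1$-jets at
$y$ are then arbitrary, and the codimension is $N+1$.

If $N\geq4$ and $y\in\Pi\setminus(L_1\cup L_2)$, we may assume
$y=(1,0,1,0,\dots,0)$.  Multiply $y_0^{e-2}$ by $y_0y_2$, by $y_1y_2$, and
by $y_0y_j$ for $j\geq3$.  These forms show that the values at $y$ and a
$c\times(N-1)$ submatrix of the Jacobian matrix are arbitrary.  The
codimension is at least $c+2=N>\dim\Pi$.

Thus a general tuple defines a smooth surface.

\begin{proposition}\label{NL}
There are infinitely many prime divisors $D\subseteq\cM_k$ such that the
geometric generic fiber of $\cS$ over $D$ contains a smooth rational curve.
\end{proposition}

{\it Proof}.  We first note that the geometric generic fiber over any prime
divisor has Picard number $\leq2$.  For a geometric fiber $S$, the tangent
space of $\cM$ maps onto the image of $H^0(S,N_{S/{\bf P}^{n-1}})$ in
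$H^1(S,T_S)$.  The cokernel embeds in $H^1(S,T_{{\bf P}^{n-1}}|_S)$, which
by the Euler sequence embeds in the line $H^2(S,\cO_S)$.  The
Kodaira-Spencer map along a divisor therefore has cokernel of dimension
$\leq2$, and Proposition~\ref{picard} applies.

Let $S_0$ be a fiber containing disjoint lines $L_1,L_2$, and let $A$ be the
henselian local ring of $\cM_k$ at the corresponding point.  The classes
$h,L_1,L_2$ have Gram determinant $4h^2+4$, so they span a lattice
$\Lambda$ of signature $(1,2)$.  By the Borel density theorem \cite{BO},
the orbit of $L_1$ under ${\rm SO}(\Lambda)$ is Zariski dense in the quadric
$\delta^2=-2$.  Hence the classes $\delta\in\Lambda$ with $\delta^2=-2$ do
not lie in finitely many sublattices of rank two.

Let $\delta$ be such a class.  The relative Picard scheme of $\cS$ is
unramified, so the locus in ${\rm Spec}\,A$ over which $\delta$ extends is
a closed subscheme.  After completion it is defined by one equation
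(\cite[section 1]{DE2}).  Thus $\delta$ extends over $A/{\mathfrak
p}_\delta$ for some prime ${\mathfrak p}_\delta$ of height $\leq1$.  The
height is $1$ by Lemma~\ref{Hf}, so ${\mathfrak p}_\delta$ lies over the
generic point of a prime divisor $D_\delta$.  The geometric generic fiber
over $D_\delta$ has a divisor class of square $-2$.  By Riemann-Roch, this
class or its negative is effective.  Some component of the effective
divisor has negative square, and it is a smooth rational curve by
adjunction.

For a fixed prime ${\mathfrak p}$ of height one, the classes in $\Lambda$
that extend over $A/{\mathfrak p}$ form a subgroup.  Its rank is at most
$2$, by the first paragraph and the constancy of intersection numbers.
Hence there are infinitely many distinct ${\mathfrak p}_\delta$.  Only
finitely many primes of $A$ lie over the generic point of a given divisor,
so there are infinitely many distinct $D_\delta$.

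\section{The generic Calabi-Yau complete intersection}

Let $T$ be the affine space over $\Fp$ whose coordinates are the
coefficients of the following forms: a linear form $v$ in $x_1,\dots,x_n$,
and forms
\[ g_0,g_1,\quad f_2,\dots,f_r,\quad f_1',\dots,f_r' \]
in $x_0,\dots,x_n$, with $\deg g_i=d_1-1$ and $\deg f_j=\deg f_j'=d_j$.
Let $K$ be the function field of $T$, and put
\[ f_1=x_0g_1-vg_0. \]
The equations $f_j+\epsilon f_j'=0$, $j=1,\dots,r$, define a flat
projective scheme ${\mathcal X}$ over $K[\epsilon]_{(\epsilon)}$.  Its
geometric generic fiber $X$ is as in Theorem~\ref{main1}, and $K(\epsilon)$
is purely transcendental over the field generated by the coefficients of
the equations of $X$.  Let $X_0$ be the geometric special fiber.

For a form $g$, write $\bar{g}=g(uv,x_1,\dots,x_n)$.  Define a morphism
$\zeta:T\times{\bf A}^1\to E$ by
\begin{equation}\label{zeta}
\zeta=(\bar{g}_0-u\bar{g}_1,\bar{f}_2,\dots,\bar{f}_r).
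\end{equation}
The form $\bar{g}$ differs from $g(0,x_1,\dots,x_n)$ by terms that involve
only $u$, $v$, and the other coefficients of $g$.  It follows that
\begin{equation}\label{coord}
\text{the coefficients of $\zeta$, $v$, $\bar{g}_1$ are part of a
coordinate system on $T\times{\bf A}^1$.}
\end{equation}
In particular, $\zeta$ gives an embedding $M\subseteq K(u)$, and $K(u)$ is
purely transcendental over $M$.  A prime divisor of $P_k$ is defined by an
irreducible multihomogeneous polynomial $\Phi$ on $E_k$, and
$\Phi\circ\zeta$ is irreducible by \eqref{coord}.

\begin{lemma}\label{hyp1}
The embedding $M\subseteq K(u)$ satisfies \eqref{hyp}.
\end{lemma}

{\it Proof}.  Let $\Phi$ define a prime divisor $D$ of $P_k$.  We claim
that $\Phi\circ\zeta$ involves $u$.  Let $(h_1,\dots,h_r)\in E(k)$, and let
$v,a_1,\dots,a_r$ be forms over $k$ in $x_1,\dots,x_n$ with $\deg v=1$ and
$\deg a_j=e_j-1$.  At a point of $T$ where $g_0=h_1+x_0a_1$, $g_1=0$, and
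$f_j=h_j+x_0a_j$ for $j\geq 2$, we have $\zeta=(h_j+uva_j)_j$.  If the
claim were false, $\Phi$ would be invariant under translation by every
$(va_j)_j$.  These tuples span $E$, so $\Phi$ would be constant.

The place of $Kk(u)$ defined by $\Phi\circ\zeta$ is therefore trivial on
$Kk$, hence unramified in $K^{\rm sep}(u)$.  By \eqref{coord} it lies over
the place $D$ of $Mk$, with ramification index one and purely
transcendental residue extension.  So $D$ is unramified in the Galois
extension $M'$ of Lemma~\ref{galois}.  This holds for every $D$, and $P_k$
is smooth and simply connected.  By purity, $M'=Mk$.

\smallskip
Let $U\subseteq{\bf A}^1_{\bar{K}}$ be the open set where \eqref{zeta}
defines a smooth surface.  The threefold of section 3 is now
\[ Y=\{(x,u)\in{\bf P}^n\times U\mid x_0=uv,\ g_0=ug_1,\
f_2=\dots=f_r=0\}. \]
Let $Y^\circ\subseteq Y$ be the complement of the locus $v=g_1=0$.  That
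locus is the product of $U$ with the finite set
$x_0=v=g_0=g_1=f_2=\dots=f_r=0$, so it has dimension $\leq1$.  The
projection to ${\bf P}^n$ identifies $Y^\circ$ with an open subscheme of
$X_0$.  The inverse is given by $u=x_0/v$ where $v\neq0$, and by
$u=g_0/g_1$ where $g_1\neq0$.

\begin{lemma}\label{two}
Let $D$ be as in Proposition~$\ref{NL}$.  At least two points of
$U(\bar{K})$ map to the generic point of $D$.  The fiber of $Y$ over any
such point contains a smooth rational curve that lies in $Y^\circ$.
\end{lemma}

{\it Proof}.  Let $\tilde{D}\subseteq E_k$ be the hypersurface $\Phi=0$
corresponding to $D$.  The substitutions $h_j\mapsto h_j+c_jh_1$, where
$j\geq2$ and $\deg c_j=e_j-e_1$, form a connected group and do not change
the surface.  The translates of $\tilde{D}$ under this group are not dense
in $E_k$, by Lemma~\ref{Hf}.  So the group preserves $\tilde{D}$.  If
$\tilde{D}$ were also invariant under all translations of $h_1$, it would
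be invariant under adding to $h_j$ any product of forms of degrees $e_1$
and $e_j-e_1$.  It would then be invariant under all translations, which is
absurd.

Hence there are a point $(h_1,\dots,h_r)\in\tilde{D}(k)$ and forms $v,a$ over
$k$, of degrees $1$ and $e_1-1$, such that the polynomial
$\Phi(h_1+cva,h_2,\dots,h_r)$ in $c$ is not zero.  At a point of $T$ with
this $v$ and with $g_0=h_1-x_0a$, $g_1=-x_0a$, $f_j=h_j$, we have
\[ \zeta=(h_1+u(u-1)va,h_2,\dots,h_r). \]
Thus $\Phi\circ\zeta$ specializes to a nonzero polynomial in $u$ with the
roots $0$ and $1$.  Among polynomials of bounded degree, those of the form
$(\alpha u+\beta)^j$ with $j\geq0$ make up a closed set.  It follows that
$\Phi\circ\zeta\in\bar{K}[u]$ is not of this form, so it has two distinct
roots.

A root gives a $\bar{K}$-point of the irreducible hypersurface
$\Phi\circ\zeta=0$ lying over the generic point of $T_k$.  It is therefore
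centered at the generic point of the hypersurface.  By \eqref{coord}, it
maps to the generic point of $\tilde{D}$, and the coefficients of $v$ and
$\bar{g}_1$ at this point are algebraically independent over
$k(\tilde{D})$.  The fiber contains a smooth rational curve defined over the
algebraic closure of $k(\tilde{D})$.  The generic forms $v$ and $\bar{g}_1$
have no common zero on this curve, so it lies in $Y^\circ$.

\begin{lemma}\label{lift}
Let $C\subseteq Y^\circ\subseteq X_0$ be a complete smooth rational curve.
For a suitable ring $R$ as in Lemma~$\ref{special}$, $C$ is the geometric
special fiber of a smooth proper curve ${\mathcal C}\subseteq{\mathcal
X}_R$.
\end{lemma}

{\it Proof}.  We first show that $[C]$ is an isolated point of the Hilbert
scheme of $X_0$.  The nearby points are complete smooth rational curves in
$Y^\circ$, and each lies in a fiber over the affine curve $U$.  The value of
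$u$ cannot vary in a family of such curves, because the geometric generic
fiber of $Y\to U$ has Picard number one.  Within its own fiber $C$ does not
move, because $C^2=-2$.

The threefold $X_0$ is smooth along $C$ and has trivial dualizing sheaf.
The normal bundle $N_C$ thus has rank $2$ and degree $-2$, so
$\chi(N_C)=0$.  By \cite[Theorem I.2.15]{KO}, the Hilbert scheme of
${\mathcal X}$ over $K[\epsilon]_{(\epsilon)}$ has dimension at least
$\chi(N_C)+1=1$ at $[C]$.  As $[C]$ is isolated in the special fiber, it is
the specialization of a point defined over a finite extension of
$K(\epsilon)$.  The extensions of the valuation are all conjugate, and the
decomposition group maps onto $G_K$.  So a conjugate of this point
specializes to $C$ itself for our chosen valuation.

\smallskip
{\it Proof of Theorem $\ref{main1}$}.  Choose distinct divisors
$D_1,D_2,\dots$ as in Proposition~\ref{NL}, and for each $D_i$ choose one
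curve $C_i\subseteq Y^\circ$ as in Lemma~\ref{two}.  Let $V$ be the
$\Ql$-vector space with basis the $C_i$.  By Lemmas~\ref{Hf},
\ref{hyp1}, and~\ref{two}, Theorem~\ref{indep} applies and gives $V\cap
N(Y)=0$.

By Lemma~\ref{open}, an element of $V\cap N(Y^\circ)$ is congruent modulo
$N(Y)$ to a combination of the finitely many curves in $Y\setminus
Y^\circ$.  Hence $V\cap N(Y^\circ)$ is finite-dimensional.  By the same
lemma, so is $V\cap N(X_0)$.

Lift each $C_i$ to a curve $\tilde{C}_i\subseteq X$ by Lemma~\ref{lift}.  By
Lemma~\ref{special}, the linear combinations of the $\tilde{C}_i$ that lie
in $N(X)$ form a finite-dimensional space.  By Lemma~\ref{nocurve} and
Proposition~\ref{alg}, this space contains every relation among the
$\tilde{C}_i$ in $B(X)$.  Therefore the $\tilde{C}_i$ span an
infinite-dimensional subspace of $B(X)$.

\section{The Dwork quintic}

For $m\geq2$ and $t\neq0$, put
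\[ Z^{(m)}_t=\{y\in{\bf G}_{\rm m}^{m+1}\mid y_1+\cdots+y_{m+1}=1,\
y_1\cdots y_{m+1}=t\}. \]
If $t=\lambda^{-m-1}$, this is isomorphic to the hypersurface
$x_1+\cdots+x_m+(x_1\cdots x_m)^{-1}=\lambda$ in ${\bf G}_{\rm m}^m$.  We
shall use the following result of Rojas-Le\'on and Wan \cite[section
2]{RW}, which is valid for all $p$.

\begin{proposition}\label{RW}
Let $\lambda$ be an indeterminate and $t=\lambda^{-m-1}$.  The
representation of $G_{\Fp(\lambda)}$ on $H^{m-1}_c(Z^{(m)}_t,\Ql)$ is an
extension of a geometrically irreducible representation ${\mathcal F}_m$ of
dimension $m$ by a trivial representation.  The inertia group at
$\lambda=\infty$ acts unipotently on ${\mathcal F}_m$, with a single Jordan
block.
\end{proposition}

The representation ${\mathcal F}_m$ remains irreducible on every open
subgroup of $G_{k(\lambda)}$.  Indeed, such a subgroup acts semisimply, and
it contains an element that acts by a single unipotent Jordan block.

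From now on $K=\Fp(t)$ with $t=\lambda^{-5}$, and $Z=Z^{(4)}_t$.  We
construct the data of section 3 from a well-known K3 fibration of $Z$ (see
\cite{DHNT}).  Let $M=\Fp(z)$ and consider the quartic surface over $M$
\begin{equation}\label{quartic}
y_1y_2y_3y_4=zw^4,\qquad w=y_1+y_2+y_3+y_4.
\end{equation}
It is the union of $Z^{(3)}_z$ and the four lines $y_i=w=0$.  A singular
point of $Z^{(3)}_z$ would force $256z=1$, so the only singularities are
the six points $y_i=y_j=w=0$.  At each of them the equation reads
$y_iy_j=({\rm unit})\cdot w^4$.  These are rational double points of type
$A_3$, and each is resolved over $M$ by a chain of three projective lines.
The resolution is a K3 surface.  We spread it out to a smooth projective
family $\cS\to\cM$ over a dense open set $\cM\subseteq{\bf G}_{\rm m}$,
with $Z^{(3)}_z$ an open subset of the fiber over $z$.

\begin{lemma}\label{tate}
Every fiber of $\cS$ over $\cM(k)$ contains an integral curve whose class
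has nonzero image in $W$.
\end{lemma}

{\it Proof}.  Let $S$ be the geometric generic fiber.  The complement of
$Z^{(3)}_z$ in $S$ is a union of rational curves.  So the kernel and
cokernel of $H^2_c(Z^{(3)}_z,\Ql)\to H^2(S,\Ql)$ have finite geometric
monodromy.  By Proposition~\ref{RW} and semisimplicity, $H=H_f\oplus H'$,
where $H'$ has dimension $3$ and is irreducible under every open subgroup
of $G_{Mk}$.  This decomposition is orthogonal and $G_M$-stable.  Thus
$W\cong H'$ is an orthogonal representation of odd dimension.

It follows that Frobenius at any closed point of $\cM$ has an eigenvalue
$\pm1$ on $H'$, so its square fixes a nonzero vector of $H'$.  The Tate
conjecture holds for K3 surfaces over finite fields (\cite{MP} for odd $p$,
\cite{KM,IIK} for $p=2$).  Hence this vector is a $\Ql$-linear combination
of classes of curves, and one of these classes is not in $H_f$.

\smallskip
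Embed $M$ in $K(u)$ by
\begin{equation}\label{zu}
z=\frac{t}{u(1-u)^4}.
\end{equation}
Let $U\subseteq{\bf A}^1_{\bar{K}}$ be the inverse image of $\cM_k$, and let
$Y\to U$ be the pullback of $\cS$.  Let $Y^\circ\subseteq Y$ be the open
set whose fibers are the surfaces $Z^{(3)}_z$.  The map
\[ (y_1,\dots,y_4,u)\mapsto((1-u)y_1,\dots,(1-u)y_4,u) \]
identifies $Y^\circ$ with an open subset of $Z$.

\begin{lemma}\label{hyp2}
The embedding \eqref{zu} satisfies \eqref{hyp}, and every point of $\cM(k)$
has five inverse images in $U(\bar{K})$.
\end{lemma}

{\it Proof}.  We have $K(u)=M(u)$, so Lemma~\ref{galois} applies.  Since
$k(z)$ is algebraically closed in $\bar{K}(z)$, the field $M'\bar{K}$ is a
Galois subextension of $\bar{K}(u)/\bar{K}(z)$ of degree $[M':k(z)]$.  The
extension $\bar{K}(u)/\bar{K}(z)$ has prime degree $5$.  It is not Galois,
because the poles of $z$ have orders $1$ and $4$.  Thus $M'=k(z)$.  For the
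second assertion, note that for $z_0\in k^\times$ the polynomial
$u(1-u)^4-t/z_0$ is irreducible over $k(t)$ and has nonzero derivative.

\begin{lemma}\label{nocurve2}
$H_3(Y)$ has no curve part.
\end{lemma}

{\it Proof}.  By the semistable reduction theorem, an open subgroup of any
inertia group acts on $H^1$ of a curve by operators $\sigma$ with
$(\sigma-1)^2=0$.  So no twist of ${\mathcal F}_4^\vee$ has a curve part.
The other constituents of $H_3(Z)$ have even weight by
Proposition~\ref{RW}.  Hence $H_3(Z)$ has no curve part.  Now use the exact
sequences
\[ H_3(Z)\to H_3(Y^\circ)\to H_2(Z\setminus Y^\circ),\qquad
H_3(\Delta)\to H_3(Y)\to H_3(Y^\circ), \]
where $\Delta=Y\setminus Y^\circ$.  The weights of $H_2(Z\setminus
Y^\circ)$ are $\geq0$, so $H_3(Y^\circ)$ has no curve part.  The components
of $\Delta$ are rational surfaces, so $\Delta$ has a dense open subset
$\Delta'$ that is a disjoint union of open subsets of ${\bf A}^2$.  The
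module $H_3(\Delta)$ embeds in $H_3(\Delta')=H^1(\Delta',\Ql(1))$, which is
pure of weight $0$.  The lemma follows.

\smallskip
{\it Proof of Theorem $\ref{main2}$}.  By Lemmas~\ref{tate}
and~\ref{hyp2}, Theorem~\ref{indep} applies to every finite subset of
$\cM(k)$.  With Lemma~\ref{nocurve2} and Proposition~\ref{alg}, this shows
that $B(Y)$ is infinite-dimensional.  By \eqref{locB}, so is $B(Y^\circ)$,
and therefore so is $B(Z)$.

Write the equation of $X$ as $\sum_{i\in{\bf Z}/5}m_i=\lambda\Pi$, where
$\Pi=x_0\cdots x_4$, and where $m_i=x_i^5$ if $p\neq5$ and $m_i=x_i^4x_{i+1}$
if $p=5$.  The exponent matrix of the $m_i$ has determinant $5^5$ or
$4^5+1$.  The five functions $m_i/(\lambda\Pi)$ therefore define a finite
surjective map from the torus $\Pi\neq0$ in ${\bf P}^4$ onto the subvariety
$y_1\cdots y_5=t$ of ${\bf G}_{\rm m}^5$.  The inverse image of $Z$ is the
open subset $X^\circ$ of $X$ where $\Pi\neq0$.  Both maps
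\[ B(X)\to B(X^\circ)\to B(Z) \]
are surjective, so $B(X)$ is infinite-dimensional.

It remains to check that $X$ is smooth.  For $p\neq5$ this follows by
specializing to $\lambda=0$.  For $p=5$, at a singular point the
derivations $x_i\partial/\partial x_i$ give $m_{i-1}-m_i=\lambda\Pi$ for all
$i$.  Hence $\lambda\Pi=\sum m_i=5m_0-10\lambda\Pi=0$.  The $m_i$ are then
all equal, and one of them is zero, so all are zero.  Choose $i$ with
$x_i\neq0$.  Then $x_{i-1}=x_{i+1}=0$, and the partial derivative of the
equation with respect to $x_{i+1}$ is $x_i^4\neq0$.  This is a
contradiction.

\section{Appendix}

In characteristic $p$, independent divisor classes need not have
independent Chern classes in $H^1(\Omega^1)$.  We show here that for K3
surfaces this causes no difficulty in a sufficiently large family.  The
argument follows Ogus \cite[sections 1 and 2]{OG}.  For a K3 surface $S$ in
any characteristic, $H^0(S,\Omega^1_S)=0$, $\dim H^1(S,T_S)=20$, and the
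Hodge spectral sequence degenerates (\cite[section 1]{DE2}).

\begin{proposition}\label{picard}
Consider a smooth projective family of K3 surfaces over a smooth connected
$k$-variety $D$.  Suppose that the cokernel of the Kodaira-Spencer map at
the generic point has dimension $c\leq9$.  Then the geometric generic fiber
$S$ has Picard number $\leq c$.
\end{proposition}

{\it Proof}.  Let $L_1,\dots,L_\rho$ be a basis of ${\rm Pic}(S)$.  The
Picard scheme of a K3 surface is \'etale.  So after replacing $D$ by a
variety \'etale over it, we may assume that the $L_i$ are defined on the
total space.  Their de Rham classes $c(L_i)\in F^1H^2_{\rm dR}(S)$ are
horizontal for the Gauss-Manin connection $\nabla$.  Let $V$ be their span,
and let $\bar{V}$ be the image of $V$ in $F^1/F^2=H^1(S,\Omega^1_S)$.

On the graded pieces of the Hodge filtration, $\nabla$ is cup product with
the Kodaira-Spencer class (\cite[1.4.1]{KA}).  So $\bar{V}$ is orthogonal
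to the image of the Kodaira-Spencer map under the perfect pairing
\[ H^1(S,T_S)\times H^1(S,\Omega^1_S)\to H^2(S,\cO_S), \]
and $\dim\bar{V}\leq c$.  Suppose that $V$ contained the line $F^2$.  It
would then contain the derivatives of a generator of $F^2$, and we would
have $\dim\bar{V}\geq20-c>c$.  Therefore
\begin{equation}\label{F2}
V\cap F^2=0\quad\text{and}\quad\dim V\leq c.
\end{equation}

It remains to prove that the $c(L_i)$ are linearly independent.  Let
$Z\Omega^1$ be the sheaf of closed $1$-forms.  Since $H^1(S,\cO_S)=0$, the
group $H^1(S,Z\Omega^1)$ embeds in $F^1H^2_{\rm dR}(S)$.  It contains the
$c(L_i)$, which are represented by cocycles of logarithmic forms.  The
Cartier operator $H^1(S,Z\Omega^1)\to H^1(S,\Omega^1_S)$ is
$p^{-1}$-linear and sends $c(L_i)$ to its image in $F^1/F^2$.  A relation
$\sum a_ic(L_i)=0$ thus implies that $\sum a_i^{1/p}c(L_i)\in F^2$, and
this sum is zero by \eqref{F2}.  The space of relations is therefore stable
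under $(a_i)\mapsto(a_i^{1/p})$, so it is spanned by relations with
coefficients in $\Fp$.

Finally, consider the exact sequences of \'etale sheaves
\[ 0\to\cO_S^\times\xrightarrow{p}\cO_S^\times\xrightarrow{d\log}
\Omega^1_{\log}\to0,\qquad
0\to\Omega^1_{\log}\to Z\Omega^1\xrightarrow{1-C}\Omega^1_S\to0, \]
where $C$ is the Cartier operator.  As $H^0(S,\Omega^1_S)=0$, they show
that ${\rm Pic}(S)/p\,{\rm Pic}(S)$ embeds in $H^1(S,Z\Omega^1)$.  There is
thus no nontrivial relation over $\Fp$, and $\rho=\dim V\leq c$.

\end{document}
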